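\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,amscd,geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\LL}{\mathbb L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cK}{\mathcal K}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\bX}{\mathbf X}
\newcommand{\bT}{\mathbf T}
\newcommand{\bG}{\mathbf G}
\newcommand{\be}{\mathbf e}
\newcommand{\bmu}{\boldsymbol\mu}
\newcommand{\fB}{\mathfrak B}
\newcommand{\fN}{\mathfrak N}
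\newcommand{\fS}{\mathfrak S}
\newcommand{\ol}{\omega_{\log}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\cev}{\check{\mathrm{ev}}}
\newcommand{\st}{\mathrm{st}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\ct}{\mathrm{ct}}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title[Wall-crossing for matrix factorizations]{Wall-crossing for matrix factorizations in the gauged linear sigma model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We lift the all-genus wall-crossing formula of the gauged linear sigma model from Chow groups to derived categories and integral $K$-theory. The result holds for every model with proper critical locus. The gauge group may be nonabelian, no good lift is required, and the insertions are arbitrary matrix factorizations. The proof is by a degeneration of the moduli space. We also prove the broad vanishing conjecture of Clader, Janda, and Ruan.
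\end{abstract}

\maketitle

\section{Introduction}

A gauged linear sigma model (GLSM) consists of a GIT quotient $X$ of a vector space, a function $W$ on $X$, and an $R$-charge. Witten \cite{Wi} used these models to interpolate between sigma models and Landau--Ginzburg models. Fan, Jarvis, and Ruan \cite{FJR} attached to them curve-counting theories that depend on a stability parameter $\epsilon$. For quasimaps without a superpotential, Ciocan-Fontanine and Kim \cite{CK} predicted that a change of $\epsilon$ amounts to inserting the polynomial part of the $I$-function at additional marked points, and they proved this for complete intersections in projective space.

Clader, Janda, and Ruan \cite{CJR}, with an appendix by Zhou, proved such a formula in all genera for the GLSM of a complete intersection in weighted projective space. Their theorem is an identity in rational Chow groups. It assumes that the weights divide the degrees, that a good lift exists, and that the insertions are of compact type. Zhou treated Fermat singularities \cite{Z1}, and then all GIT quotients without superpotential \cite{Z2}. Zhang and Zhou \cite{ZZ} carried the latter result over to rational $K$-theory. In the presence of a superpotential, Tseng and You \cite{TY} proved a $K$-theoretic formula in genus zero for Fermat polynomials.

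The algebraic constructions that allow broad insertions \cite{PV,CFGKS,FK} go through an object finer than a cycle or a $K$-class, namely a functor on the category of matrix factorizations of $W$. The purpose of this paper is to prove wall-crossing at this level, for an arbitrary GLSM.

\subsection{Statement of results}

Assume that the critical locus $Z\subset X$ of $W$ is proper. By \cite{FJR,CGLLZ}, there are proper moduli spaces $Z^\epsilon_{g,n,\beta}$ of $\epsilon$-stable Landau--Ginzburg quasimaps to $Z$. We write $|\beta|$ for the degree of the class $\beta$. An $n$-point insertion $F$ is a matrix factorization on the $n$th power of the inertia stack of $X$, with gradings that record descendents. It determines a $2$-periodic complex $\cK^\epsilon_{g,n,\beta}(F)$ supported on $Z^\epsilon_{g,n,\beta}$. We write $*$ for the Thom--Sebastiani product of insertions, and $\st$ for the forgetful map to $\overline{\mathcal M}_{g,n}$, or to a point if $2g-2+n\le0$.

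In Section~\ref{sec:I} we define one-point insertions $\mu_\beta$. The class of $\mu_\beta$ is the Laurent polynomial part of the coefficient $I_\beta(q)$ of the $K$-theoretic $I$-function.

\begin{theorem}\label{thm:1}
Consider any GLSM with proper critical locus. Let $0<\epsilon<\epsilon'\le\infty$ and $2g-2+n+\epsilon|\beta|>0$. For every $n$-point insertion $F$, the periodic complex $\st_*\cK^\epsilon_{g,n,\beta}(F)$ has a finite filtration with associated graded
\begin{equation}\label{eq:main}
\bigoplus_{k\ge0}\Bigg(\bigoplus_{\substack{\beta_0+\dots+\beta_k=\beta\\ 1/\epsilon'<|\beta_1|,\dots,|\beta_k|\le1/\epsilon}}\st_*\cK^{\epsilon'}_{g,n+k,\beta_0}(F*\mu_{\beta_1}*\dots*\mu_{\beta_k})\Bigg)^{\fS_k}.
\end{equation}
In particular, the two complexes have the same class in integral $K$-theory.
\end{theorem}

Invariants under the symmetric group $\fS_k$ replace the usual factor $1/k!$, as in Givental's permutation-equivariant theory \cite{Gi}. In genus zero we deduce a $K$-theoretic mirror theorem for every such GLSM (Corollary~\ref{cor:mirror}).

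The Landau--Ginzburg phase studied in \cite{CJR} is the hybrid model of Example~\ref{ex:hybrid}. There one has morphisms $c$ and $b_{\vec\beta}$ that turn rational tails and marked points into basepoints \cite[Section 3.2]{CJR}, and more can be said.

\begin{theorem}\label{thm:2}
For the hybrid model, with arbitrary weights, the following hold.
\begin{enumerate}
\item With the hypotheses and the range of summation of Theorem~\ref{thm:1}, in $G_0(Z^\epsilon_{g,n,\beta})$ one has
\[
[\cK^\epsilon_{g,n,\beta}(F)]=\sum_{k\ge0}\Big(\sum_{\vec\beta}b_{\vec\beta*}c_*[\cK^{\epsilon'}_{g,n+k,\beta_0}(F*\mu_{\beta_1}*\dots*\mu_{\beta_k})]\Big)^{\fS_k}.
\]
\item If $F$ is the structure sheaf of the zero section, the Riemann--Roch class of $[\cK^\epsilon_{g,n,\beta}(F)]$ is the virtual cycle $[Z^\epsilon_{g,n,\beta}]^\vir$ of \cite{CJR} plus terms of lower dimension.
\item If $\phi\in H^*_{\mathrm{CR}}(X)$ is annihilated by the Euler class of the normal bundle to the zero section of the inertia stack, then $\ev_i^*\phi\cap[Z^\epsilon_{g,n,\beta}]^\vir=0$.
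\end{enumerate}
\end{theorem}

Part (3) is the broad vanishing conjecture of \cite[Section 2.5]{CJR}. As explained there, it implies that the terms of their wall-crossing formula depend only on the compact-type insertions, and not on chosen lifts to $H^*_{\mathrm{CR}}(X)$.

The proof of Theorem~\ref{thm:1} uses a degeneration in place of torus localization. At the wall $1/\epsilon=a$, rational tails of degree $a$ are exchanged with basepoints of length $a$. Let $t_i$ be the parameters that smooth the nodes of these tails. We adjoin a parameter $s$ and factorizations $s=t_iv_i$, and we allow a basepoint of length $a$ on the $i$th tail only if $v_i\neq0$, and elsewhere only if $s\neq0$. This gives a proper family over the $s$-line. Its general fiber is the moduli space on one side of the wall, and its special fiber has one piece for each term of \eqref{eq:main}.

Several ingredients have precedents. The proof in \cite{CK} also uses a one-parameter degeneration, coming from MacPherson's graph construction. The $v_i$ are relatives of Zhou's calibrations \cite{Z2} and Woodward's scalings \cite{Wo}. Semistable quasimaps on a wall appear in \cite{Z2,St}. For other constructions of $K$-theoretic invariants of critical loci, see \cite{CTZ}.

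\subsection{Plan of the paper}

Section~\ref{sec:defs} defines the complexes $\cK(F)$ and $\mu_\beta$. Section~\ref{sec:statements} reduces the wall-crossing formulas to a single wall and derives the mirror theorem. The degeneration is constructed in Section~\ref{sec:deg}, and the single-wall formula is proved in Section~\ref{sec:proof}. Section~\ref{sec:cycles} proves the last two parts of Theorem~\ref{thm:2}.

\section{Definitions and setup}\label{sec:defs}

We work with derived stacks over $\C$, and all functors are derived. Properties such as properness refer to the classical truncation. We write $\Coh$ for bounded complexes with coherent cohomology, and $G_0$ for its Grothendieck group. For morphisms of finite-type stacks with affine stabilizers, pushforward has finite cohomological dimension and satisfies base change and the projection formula \cite[Section 1.4]{DG}.

\subsection{Gauged linear sigma model}

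Let $V$ be a representation of a reductive group $\Gamma$. Let $\chi$ and $\vartheta$ be characters of $\Gamma$, with $\chi$ surjective, and put $G=\ker\chi$. We assume that the semistable locus $V^{ss}$ for $\vartheta|_G$ is nonempty and equals the stable locus, and we put $X=[V^{ss}/G]$. The $R$-charge is the action of $\Gamma/G=\C^*$ on $X$. The superpotential $W$ is a polynomial on $V$ of weight $\chi$, and its critical locus $Z\subset X$ is assumed proper.

A polynomial $f$ on $V$ is \emph{homogeneous} if it has $\Gamma$-weight $k_f\vartheta+c_f\chi$ with $k_f\ge0$. These polynomials form a finitely generated bigraded ring $R$, and the coarse space $|X|$ is $\operatorname{Proj}R$ for the grading by $k_f$. Following \cite{CGLLZ}, fix a finite set $S$ of homogeneous elements with $k_f>0$ whose common zero set is $V\setminus V^{ss}$. We normalize $\vartheta$ so that
\[
\max_{f\in S}c_f=0.
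\]
To arrange this, replace $\vartheta$ by $m\vartheta+m'\chi$ and each $f$ by $f^m$, where $m'/m=\max c_f/k_f$. This only reparameterizes the stability conditions of \cite{CGLLZ}. For a good lift in the sense of \cite{FJR}, one can take all $c_f=0$.

\begin{example}\label{ex:hybrid}
In the \emph{hybrid model}, $(g,t)\in\Gamma=(\C^*)^2$ acts on $\C^M\times\C^N$ by $x_i\mapsto g^{w_i}x_i$ and $p_j\mapsto g^{-d}tp_j$. The characters are $\chi=t$ and $\vartheta=g^{-d}t$, and $S=\{p_1,\dots,p_N\}$. The superpotential is $W=\sum p_jW_j(x)$, where the $W_j$ have degree $d$ and cut out a smooth complete intersection in the stack $\PP(w_1,\dots,w_M)$. The critical locus is the zero section $Z=\PP(d,\dots,d)$.
\end{example}

\subsection{State space}

Let $IX$ be the inertia stack of $X$. Let $\iota$ be its involution that inverts the automorphism and applies $-1\in\Gamma/G$, so that $\iota^*W=-W$. Put $Y=IX\times B\C^*$, and let $q$ be the tautological line bundle on $B\C^*$. Let $Y_{(n)}$ be the derived zero fiber of $W^{\boxplus n}\colon Y^n\to\A^1$. Thus $Y_{(1)}=IX_0\times B\C^*$, where $IX_0$ is the derived zero fiber of $W$ on $IX$. Also $Y_{(0)}=\Spec\C[\varepsilon]$, with $\varepsilon$ in degree $-1$.

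An \emph{$n$-point insertion} is an object of $\Coh(Y_{(n)})$. The quotient of this category by the perfect complexes is our model for matrix factorizations, following \cite{Or,Pr}. The product $F*F'$ is the pushforward of $F\boxtimes F'$ along $Y_{(n)}\times Y_{(n')}\to Y_{(n+n')}$. The empty product is the residue field $\C$ of $Y_{(0)}$.

If $i$ is the inclusion of the derived zero fiber of a function, there is a natural triangle
\begin{equation}\label{eq:eta}
i^*i_*F\to F\xrightarrow{\ \eta\ }F[2].
\end{equation}
It comes by base change from $0\to\A^1$, so it commutes with pushforward along morphisms over $\A^1$. For an insertion $F$, the cone of $\eta$ is perfect, because $Y^n$ is smooth.

\subsection{Periodic complexes}\label{sec:periodic}

A \emph{periodic complex} is a quasi-coherent complex $K$ with coherent cohomology sheaves, together with an isomorphism $\eta\colon K\to K[2]$. These form a stable $\infty$-category. A finite filtration is a sequence $0=K_0\to\dots\to K_m=K$ in this category, and its associated graded is the sum of the cones. The class
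\[
[K]=[\mathcal H^0K]-[\mathcal H^1K]
\]
lies in $G_0$ of the support of $K$ and is additive in triangles. If a morphism $f$ is proper on the support, the hypercohomology spectral sequence shows that $f_*K$ is a periodic complex and that $[f_*K]=f_*[K]$. The pushforward of $K$ from a quasi-compact open substack depends only on the intersection of that substack with the support.

Suppose instead that $K$ has coherent cohomology and that $\eta\colon K\to K[2]$ has bounded cone. Put
\[
\widehat K=\lim\big(\cdots\to K[-4]\to K[-2]\to K\big).
\]
The fiber of $\widehat K\to K[-2m]$ lies in degrees at least $2m-\mathrm{const}$. Hence $\mathcal H^i\widehat K=\mathcal H^{i-2m}K$ for $m\gg0$. So $\widehat K$ is a periodic complex, and it vanishes wherever $K$ is bounded. The same estimate shows that $K\mapsto\widehat K$ commutes with exact functors that lower degrees by a bounded amount. These include pushforwards and pullbacks of finite Tor-dimension. The passage from $K$ to $[\widehat K]$ is the one used in Hochster's theta pairing \cite{Ho}.

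\subsection{Moduli space}

Curves are balanced twisted nodal curves, and each marking gerbe comes with a section. Let $\fB_{g,n,\beta}$ be the smooth Artin stack of triples $(C,P,\kappa)$ of the following kind. The curve $C$ has genus $g$ and $n$ markings, $P$ is a $\Gamma$-bundle with $C\to B\Gamma$ representable, and $\kappa\colon P(\chi)\cong\ol$. The class $\beta$ records the degrees of the line bundles $P(\alpha)$ for all characters $\alpha$ of $\Gamma$. Put
\[
L=P(\vartheta),\qquad|\beta|=\deg L,\qquad\cV=P\times_\Gamma V.
\]

A \emph{Landau--Ginzburg quasimap} is such a triple together with a section $u$ of $\cV$ that is semistable away from finitely many nonspecial points, the basepoints. Quasimaps form an open substack $\bX_{g,n,\beta}$ of the derived total space of $R\pi_*\cV$ over $\fB_{g,n,\beta}$, where $\pi$ is the universal curve. This stack is quasi-smooth. Let $Z_{g,n,\beta}$ be the reduced closed substack on which $dW(u)=0$.

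The \emph{length} of a nonspecial point $x$ is
\[
\ell(x)=\min_{f\in S}\frac{\ord_x(u^*f)+c_f}{k_f}.
\]
It is upper semicontinuous, and it is positive only at basepoints. A quasimap is \emph{$\epsilon$-stable} if all lengths are at most $1/\epsilon$ and $L^\epsilon\otimes\ol$ is ample. A superscript $\epsilon$ denotes this open locus.

\begin{theorem}[{\cite[Theorems 2.4 and 2.5]{CGLLZ}}; \cite{FJR} for a good lift]\label{thm:proper}
For fixed $g$, $n$, and $|\beta|$, the union of the stacks $\bX^\epsilon_{g,n,\beta}$ is a separated Deligne--Mumford stack of finite type, and each $Z^\epsilon_{g,n,\beta}$ is proper.
\end{theorem}

Some $u^*f$ with $f\in S$ is nonzero on any given component of $C$. Hence $\deg L\ge0$ on every component with $\deg\ol\ge0$, and ampleness on such a component does not depend on $\epsilon$. Lengths and degrees have bounded denominators. So stability changes only when $1/\epsilon$ crosses a \emph{wall}, and the walls lie in a discrete subgroup of $\Q$. We write $\epsilon=\infty$ for the last chamber.

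\subsection{Evaluation maps and the virtual complex}

The residue trivializes $\ol$ at each marking. So $u$ and the orbifold cotangent line $\LL_i$ define $\ev_i\colon\bX_{g,n,\beta}\to Y$, with $\ev_i^*q=\LL_i$. The section $W(u)$ is a point of the total space of $R\pi_*\ol$, and its residues are the functions $W\circ\ev_i$. In the triangle
\[
R\pi_*\ol\to\cO^n\to R\pi_*\omega[1],
\]
the composite of the second map with the trace is the sum $\cO^n\to\cO$. This gives a null-homotopy of the sum of the residues, and hence a morphism
\[
\ev\colon\bX_{g,n,\beta}\to Y_{(n)}.
\]

\begin{definition}
The \emph{virtual complex} of an insertion $F$ is $\cK_{g,n,\beta}(F)=\widehat{\ev^*F}$, formed using \eqref{eq:eta}. Its restriction to $\bX^\epsilon_{g,n,\beta}$ is $\cK^\epsilon_{g,n,\beta}(F)$.
\end{definition}

Perfect complexes on a quasi-smooth stack are locally bounded. So $\cK(F)$ is defined, and it vanishes if $F$ is perfect. In a local Koszul presentation of $\bX_{g,n,\beta}$, it is the tensor product of the pulled-back matrix factorization with a Koszul factorization. It is thus an intrinsic form of the construction of \cite{PV,CFGKS,FK}. We will not need a global comparison with these papers.

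\begin{lemma}
The complex $\cK_{g,n,\beta}(F)$ is supported on $Z_{g,n,\beta}$.
\end{lemma}
\begin{proof}
The source and target of $\ev$ are quasi-smooth. So $\ev$ is quasi-smooth wherever it induces a surjection on $H^1$ of tangent complexes. For $Y_{(n)}$, this group is a quotient of $T_0\A^1=\C$. Let $\Sigma$ be the divisor of markings. By construction, the composite $H^1(\cV(-\Sigma))\to H^1(T_{\bX})\to H^1(T_{Y_{(n)}})$ is induced by
\[
dW(u)\colon H^1(C,\cV(-\Sigma))\to H^1(C,\omega_C)=\C.
\]
By Serre duality, this is onto unless $dW(u)=0$. Away from $Z_{g,n,\beta}$, therefore, $\ev$ has finite Tor-dimension and $\ev^*F$ is locally bounded.
\end{proof}

\subsection{The $I$-function}\label{sec:I}

Let $a=|\beta|>0$. A \emph{tail} of class $\beta$ is a point of the open substack $\cT_\beta\subset\bX_{0,1,\beta}$ on which the curve is smooth. The curve is then $\PP(1,r)$ for some $r$. Let $\LL$ be the cotangent line at the marking, and let $\cev\colon\cT_\beta\to IX_0$ be evaluation followed by $\iota$.

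On the complement $\A^1$ of the marking, choose a coordinate $w$ and a frame $\be$ of $L$. For homogeneous $f$ we have
\begin{equation}\label{eq:poly}
u^*f=f(w)\,\be^{k_f}(dw)^{c_f},\qquad\deg f(w)\le m_f:=k_fa-c_f,
\end{equation}
with equality exactly when $u^*f$ is nonzero at the marking. Equality holds for some $h\in S$, and $m_h>0$. In particular, all lengths on a tail are at most $a$.

Call the tail \emph{constant} if, for some choice of $w$, no $f(w)$ has a term of degree less than $m_f$. This can be tested on a finite set of generators of $R$, after translating $w$ so that $h(w)$ has no term of degree $m_h-1$. So constant tails form a closed subset.

\begin{lemma}\label{lem:constant}
A tail with $dW(u)=0$ is constant if and only if it has a point of length $a$.
\end{lemma}
\begin{proof}
The point $w=0$ has length $a$ exactly when no $f(w)$ with $f\in S$ has a term of degree less than $m_f$. Suppose this holds. Trivializing $\ol$ by $dw/w$ gives a morphism from $\{w\ne0\}$ to $|Z|$, whose composite with the map $|Z|\to\PP(k_f:f\in S)$ is constant. The latter map is affine and proper, hence finite. So the morphism to $|Z|$ is constant. Thus $f^{k_h}/h^{k_f}$ pulls back to a constant for every homogeneous $f$, which says that $f(w)^{k_h}$ is a multiple of $w^{k_hm_f}$. The converse is clear.
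\end{proof}

Let $R\Gamma_{\mathrm{const}}$ denote local cohomology along the constant tails. For $j\in\Z$, put
\[
H_j=\cev_*\LL^j,\qquad H^c_j=\cev_*R\Gamma_{\mathrm{const}}\LL^j.
\]

\begin{definition}
The coefficients of the \emph{$I$-function} and of the \emph{mirror transformation} are
\[
I_\beta(q)=\sum_{j\in\Z}[H_j]q^j,\qquad\mu_\beta=\bigoplus_{j<0}H_jq^j\oplus\bigoplus_{j\ge0}H^c_jq^j.
\]
\end{definition}

The next proposition, proved in Section~\ref{sec:tails}, justifies these definitions.

\begin{proposition}\label{prop:mu}
The $H_j$ and $H^c_j$ lie in $\Coh(IX_0)$, and $\mu_\beta$ lies in $\Coh(Y_{(1)})$. The series $I_\beta(q)-[\mu_\beta]$ is the expansion of a rational function that is regular at $q=0$ and vanishes at $q=\infty$. Thus $I_\beta$ is rational, and $[\mu_\beta]$ is its Laurent polynomial part $[I_\beta]_+$.
\end{proposition}

\begin{example}\label{ex:I}
Let $\Gamma$ be a torus acting with weights $\alpha_i$, and let $U_i$ be the corresponding line bundles on $IX$. Then $r$ is the denominator of $\beta$. The stack of triples $(C,P,\kappa)$ underlying tails is the classifying stack of $G\times(\mathbb G_a\rtimes\C^*)$, and $\operatorname{Lie}\mathbb G_a=\LL^r$. The weight spaces of the cohomology of $P(\alpha_i)$ are the lines $U_i\otimes\LL^{r\nu}$ with $\nu\equiv\beta(\alpha_i)\bmod\Z$. Here $0\le\nu\le\beta(\alpha_i)$ for $H^0$, and $\beta(\alpha_i)<\nu<0$ for $H^1$. Taking functions and then $\mathbb G_a$-cohomology gives
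\[
I_\beta(q)=(1-q^r)\prod_i\frac{\prod_{\beta(\alpha_i)<\nu<0}(1-U_i^{-1}q^{r\nu})}{\prod_{0<\nu\le\beta(\alpha_i)}(1-U_i^{-1}q^{r\nu})}\,[\cO_{X_\beta}].
\]
Here $X_\beta$ is the locus, in the sector determined by $\beta$, where the coordinates with $\beta(\alpha_i)\notin\Z_{\ge0}$ vanish. Series of this shape are studied in \cite{AL}. In the hybrid model, substituting $q^r=e^{-z}$ and $U_i=e^{c_1(U_i)}$ and taking the lowest-order term gives the hypergeometric $I$-function of \cite{CJR,CR}.
\end{example}

\section{Statement of results}\label{sec:statements}

\subsection{Crossing one wall}

Fix a wall $a$. Put $\epsilon_-=1/a$, and let $\epsilon_+$ be slightly larger. Let $\overline M$ be a point or $\overline{\mathcal M}_{g,n_0}$ for some $n_0\le n$. The map $\st$ to $\overline M$ keeps only the first $n_0$ markings and stabilizes the coarse curve.

\begin{theorem}\label{thm:wall}
Suppose that $|\beta|+a(2g-2+n)>0$. Then $\st_*\cK^{\epsilon_-}_{g,n,\beta}(F)$ has a finite filtration with associated graded
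\[
\bigoplus_{k\ge0}\Bigg(\bigoplus_{\substack{\beta_0+\dots+\beta_k=\beta\\|\beta_1|=\dots=|\beta_k|=a}}\st_*\cK^{\epsilon_+}_{g,n+k,\beta_0}(F*\mu_{\beta_1}*\dots*\mu_{\beta_k})\Bigg)^{\fS_k}.
\]
For the hybrid model, Theorem~\ref{thm:2}(1) holds for $(\epsilon,\epsilon')=(\epsilon_-,\epsilon_+)$. If $F$ is equivariant for a group of permutations of the last $n-n_0$ markings, both statements hold equivariantly.
\end{theorem}

\begin{lemma}
Theorem~\ref{thm:wall} implies Theorem~\ref{thm:1} and Theorem~\ref{thm:2}(1).
\end{lemma}
\begin{proof}
Cross the walls in $(1/\epsilon',1/\epsilon]$ in decreasing order. At each wall, apply Theorem~\ref{thm:wall} equivariantly to every term obtained so far. A term that violates its numerical hypothesis has empty moduli space, and we discard it. In the end we obtain a sum over tuples with $|\beta_1|\ge\dots\ge|\beta_k|$, with invariants taken under the permutations that preserve degrees. This equals the $\fS_k$-invariant part of the sum over all orderings. In the hybrid model, the successive contractions compose to $b_{\vec\beta}\circ c$.

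It remains to see that no nonzero term of \eqref{eq:main} descends from a discarded one. For such a term, consider the concave function
\[
\varphi(a)=|\beta|+a(2g-2+n)-\sum_{i=1}^k\max(|\beta_i|-a,0).
\]
Its ancestor at the wall $a$ satisfies the numerical hypothesis exactly when $\varphi(a)>0$. We may take $\epsilon'$ finite. Then $\varphi(1/\epsilon)>0$ by assumption, and $\varphi(1/\epsilon')>0$ because $\bX^{\epsilon'}_{g,n+k,\beta_0}$ is nonempty. So $\varphi$ is positive in between.
\end{proof}

\subsection{The mirror theorem}

For $F,F'\in\Coh(IX_0)$, the complex $\iota^*F\otimes F'$ is bounded where $IX_0$ is smooth. Using the operator $\eta$ of the first factor, we obtain a periodic complex with proper support. Let $(F,F')\in\Z$ be the Euler characteristic of its class. Similarly, write $\langle\,\cdot\,\rangle^\epsilon_{g,n,\beta}$ for the equivariant Euler characteristic of $[\cK^\epsilon_{g,n,\beta}(\,\cdot\,)]$.

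\begin{corollary}\label{cor:mirror}
Let $|\beta|>0$, $j\ge0$, and $F\in\Coh(IX_0)$. The coefficient of $q^j$ in $(F,I_\beta-[I_\beta]_+)$ is
\[
\sum_{k\ge0}\Bigg(\sum_{\substack{\beta_0+\dots+\beta_k=\beta\\0<|\beta_1|,\dots,|\beta_k|<|\beta|}}\big\langle Fq^j*\mu_{\beta_1}*\dots*\mu_{\beta_k}\big\rangle^\infty_{0,1+k,\beta_0}\Bigg)^{\fS_k}.
\]
\end{corollary}
\begin{proof}
Take $\epsilon$ slightly larger than $1/|\beta|$. For a point of $Z^\epsilon_{0,1,\beta}$, the bundle $L\otimes\ol^{|\beta|}$ is nef of degree zero. So $\ol$ is negative on every component, and the curve is smooth. By Lemma~\ref{lem:constant}, $Z^\epsilon_{0,1,\beta}$ consists of the nonconstant tails with $dW(u)=0$. The pushforward of $\LL^j$ from the nonconstant tails is the cone of $H^c_j\to H_j$. By the projection formula, the coefficient in question is therefore $\langle Fq^j\rangle^\epsilon_{0,1,\beta}$. Now apply Theorem~\ref{thm:1}.
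\end{proof}

\section{The degeneration}\label{sec:deg}

\subsection{Extending quasimaps}

We check valuative criteria over $O=\C[[\varpi]]$, with fraction field $K$ and valuation $\val$. We pass to finite extensions without comment. The following lemma is the usual step in properness proofs for orbifold quasimaps; compare \cite{CCK}.

\begin{lemma}\label{lem:extend}
Consider a family of pointed nodal curves over $O$. Let $E$ be a smooth component of the special fiber with one special point, which is either a marking or a node that is smoothed in the generic fiber. Suppose that a twisted structure and a representable, generically semistable triple $(P,\kappa,u)$ are given off $E$. Suppose that, in a local trivialization of $\ol$, the rational map to $|X|$ is regular at the generic point of $E$. Then there is a unique representable extension across $E$ that is semistable at the generic point of $E$.
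\end{lemma}
\begin{proof}
\'Etale locally on $|X|$, the stack $X$ is a quotient by a finite group. Since $\varpi$ is a uniformizer along $E$, Abhyankar's lemma extends the map to $X$ over the generic point of $E$. This extension is unique because $X$ is separated.

On a regular surface, a triple $(P,\kappa,u)$ extends uniquely across a closed point. Indeed, vector bundles and their sections do, and a reduction from $GL_m$ to $\Gamma$ does because $GL_m/\Gamma$ is affine. At a marking, apply this on the root stack. At a node $zy=\varpi^m$, apply it on the regular stack $[\{z'y'=\varpi\}/\bmu_m]$, and then descend to the quotient by the kernel of $\bmu_m\to\Gamma$. Any representable extension pulls back to the same triple on this regular stack, so it arises in this way.
\end{proof}

We use fractional powers of sections of $L$, understood after raising to a common power. In the extension above, a rational section $\be$ generates $L$ at the generic point of $E$ if and only if the following holds: written in terms of $\be$ and a generator of $\ol$, the $u^*f$ for $f\in S$ are regular there and not all zero. We call this the \emph{frame criterion}.

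\subsection{Scaled tails}\label{sec:tails}

Consider the total space of the line bundle $\LL\otimes q$ over $\cT_\beta\times B\C^*$. Let $v$ be its tautological section and $D$ the divisor $v=0$. Let $\bT_\beta$ be the open substack obtained by removing the constant tails with $v=0$. Evaluation and $q$ give a morphism $\cev\colon\bT_\beta\to Y_{(1)}$.

\begin{lemma}\label{lem:tails}
Tails of a given degree $a>0$ form a stack of finite type, and $\bT_\beta\to Y$ is proper.
\end{lemma}
\begin{proof}
The order $r$ is bounded, since $\bmu_r$ embeds in a stabilizer of $X$. The curve $\PP(1,r)$ is simply connected, so $P$ reduces to the identity component of $\Gamma$. By Grothendieck's theorem for such curves \cite{MT}, $P$ is induced from $\cO(1)$ by a cocharacter $\lambda$ of a maximal torus. The section $u$ lies in the sum of the weight spaces of $V$ on which $\lambda\ge0$, so this sum contains a stable vector. Thus $\lambda$ lies in one of finitely many polyhedra
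\[
\{\lambda:\langle\alpha,\lambda\rangle\ge0\text{ for }\alpha\in\Delta,\ \langle\chi,\lambda\rangle=-r,\ \langle\vartheta,\lambda\rangle=ra\},
\]
where $\Delta$ is the set of weights of a stable vector. An unbounded direction would give a nontrivial one-parameter subgroup of $G$, of $\vartheta$-weight zero, along which that vector has a limit. This contradicts stability. So finitely many bundles occur, and the first claim follows.

For properness, take an $O$-point of $Y$ and a lift over $K$, and trivialize $q$ over $O$. Choose $h\in S$ that is nonzero at the closed point. Choose $w$ and $\be$ in \eqref{eq:poly} so that $h(w)$ is monic and has no term of degree $m_h-1$. Let $f$ run over a finite set of homogeneous generators of $R$ containing $S$, and write $f(w)=\sum f_lw^l$. The top coefficient $f_{m_f}$ lies in $O$, because $\pm f_{m_f}^{k_h}$ is the value of the function $f^{k_h}/h^{k_f}$ at the marking. Write $v=v_0\,dy$, where $y^r=1/w$.

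The remaining freedom in the coordinate is to replace $y$ by $y/\zeta$ for $\zeta\in K^*$. After renormalizing $\be$, this has the effect
\[
v_0\mapsto\zeta v_0,\qquad f_l\mapsto\zeta^{r(m_f-l)}f_l.
\]
The quantities $v_0$ and $f_l$ for $l<m_f$ have positive weights, and they are not all zero. So there is a unique value of $\val\zeta$ for which they all lie in $O$ and one of them is a unit.

On the corresponding model $\PP(1,r)_O$, the map to $|X|$ is regular at the generic point of the special fiber. Lemma~\ref{lem:extend} extends the quasimap, and $\be$ generates $L$ by the frame criterion. As $h$ is monic, the marking is not a basepoint. The limit lies in $\bT_\beta$ by the choice of $\zeta$. Its evaluation is the given $O$-point, because $IX$ is separated.

Conversely, on any extension the same normalization can be made over $O$, and it must have this value of $\val\zeta$. So the curve is determined, and the quasimap is determined by Lemma~\ref{lem:extend}.
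\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:mu}]
On the total space of $\LL\otimes q$, the sheaf $\cO(mD)$ pushes forward to $\bigoplus_{j\le m}\LL^jq^j$. Its local cohomology along $D$ pushes forward to $\bigoplus_{j>m}\LL^jq^j[-1]$. The triangle of local cohomology along the complement of $\bT_\beta$ splits by powers of $q$, and gives
\[
\cev_*\cO_{\bT_\beta}(mD)=\bigoplus_{j\le m}H_jq^j\oplus\bigoplus_{j>m}H^c_jq^j.
\]
The left side is coherent for every $m$, by Lemma~\ref{lem:tails}. This proves the coherence statements, and it shows that
\begin{equation}\label{eq:mu}
\mu_\beta=\cev_*\cO_{\bT_\beta}(-D).
\end{equation}

By the same lemma applied to $D$, the stack $\cT^\circ_\beta$ of nonconstant tails is proper over $IX$. Its stabilizers are affine and proper, so it is Deligne--Mumford. Choose $m>0$ such that all stabilizers act trivially on $\LL^m$. Then $\LL^m$ is generically trivial on each integral closed substack, so $1-\LL^m$ lowers the dimension of support in $G_0(\cT_\beta^\circ)$. Hence some polynomial $\Phi(\LL)=(1-\LL^m)^{m'}$ annihilates this group.

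The class $[H_j]-[H^c_j]$ is the pushforward of $\LL^j$ from $\cT^\circ_\beta$, so these classes satisfy the linear recurrence given by $\Phi$. Therefore
\[
\Phi(q)\big(I_\beta(q)-[\mu_\beta]\big)=\Phi(q)\sum_{j\ge0}([H_j]-[H^c_j])q^j
\]
is a polynomial of degree less than $\deg\Phi$.
\end{proof}

\subsection{Definition of the family}

Fix $a$, $g$, $n$, and $\beta$ as in Theorem~\ref{thm:wall}. The $\Q$-line bundle $A=L\otimes\ol^a$ then has positive total degree. Let $\fB\subset\fB_{g,n,\beta}$ be the open substack on which $L\otimes\ol^{a'}$ is ample for all $a'<a$ close to $a$. Equivalently, $A$ has nonnegative degree on each component, and degree zero only on unmarked rational tails. We call the components on which $A$ has degree zero \emph{marginal tails}. They are disjoint, and $L$ has degree $a$ on each.

Let $\bX^a\subset\bX_{g,n,\beta}$ be the open substack over $\fB$ on which all lengths are at most $a$, and let $Z^a=\bX^a\cap Z_{g,n,\beta}$. A \emph{marginal point} is a point of length $a$. Inside $\bX^a$, the $\epsilon_-$-stable quasimaps are those without marginal tails. The $\epsilon_+$-stable quasimaps are those without marginal points.

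The stack $\bX^a$ has affine stabilizers, because its curves are polarized. It is also of finite type. Indeed, replacing all marginal tails by markings gives an $\epsilon_-$-stable quasimap. On each of its components, $\deg A$ is bounded below by a positive constant and by $a\deg\ol$. This bounds the number of marginal tails, and Theorem~\ref{thm:proper} and Lemma~\ref{lem:tails} apply.

Near a curve in $\fB$ with marginal tails $E_1,\dots,E_m$, let $t_i$ be the smoothing parameter of the twisted node on $E_i$. Thus this node has a chart $[\{xy=t_i\}/\bmu_{r_i}]$. The $t_i$ are part of a system of smooth-local coordinates on $\fB$. A marginal tail specializes to a connected subcurve on which $A$ has degree zero, hence to a single marginal tail. So the marginal tails of nearby curves are exactly the deformations of those $E_i$ with $t_i=0$. The algebras
\[
\cO_\fB[s,s/t_1,\dots,s/t_m]=\cO_\fB[s,v_1,\dots,v_m]/(t_iv_i-s)
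\]
therefore glue to define an affine morphism $\widetilde\fB\to\fB\times\A^1$. This is the Rees algebra of Deligne's pole order filtration. We grade it by giving $s$ and the $v_i$ weight one.

For a nonspecial point $x$, let $v(x)=v_i$ if $x$ lies on $E_i$, and let $v(x)=s$ if $x$ lies on no marginal tail.

\begin{definition}
Let $\widetilde\bX\subset\bX^a\times_\fB\widetilde\fB$ be the locus where $v(x)\ne0$ at every marginal point $x$. Let $\widetilde Z\subset\widetilde\bX$ be the reduced preimage of $Z^a$.
\end{definition}

This locus is open. The marginal points form a closed subset of the universal curve that avoids the special points. The condition $v(x)=0$ is closed there, since it is equivalent to $v_i=0$ near a nonspecial point of $E_i$. Over $s\ne0$ all the $t_i$ are units, so
\begin{equation}\label{eq:general}
\widetilde\bX|_{s\ne0}=\bX^{\epsilon_-}_{g,n,\beta}\times\C^*.
\end{equation}

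\subsection{The special fiber}

The fiber $\widetilde\fB_0$ over $s=0$ has local equations $t_iv_i=0$. Let $J_k$ be the ideal on $\widetilde\fB_0$ generated by the products of $k$ distinct $v_i$, with $J_0=\cO_{\widetilde\fB_0}$. These ideals are globally defined, because $v_i=0$ where $t_i$ is a unit.

Let $\fN_k$ parameterize an object of $\fB$, an unordered set of $k$ marginal tails, and for each of them a vector $v_i$ in the tensor product of the two cotangent lines at its node. This tensor product is the conormal line of $t_i=0$. Setting the remaining $v_j$ to zero defines a finite morphism $\nu_k\colon\fN_k\to\widetilde\fB_0$. Locally, it is the disjoint union over sets $I$ of size $k$ of the closed subschemes
\[
\{t_i=0\text{ for }i\in I,\quad v_j=0\text{ for }j\notin I\}.
\]
The images of the $\nu_k$ cover $\widetilde\fB_0$. The sheaf $J_k/J_{k+1}$ is the direct sum of one copy of $\cO_\fB/(t_i:i\in I)$ for each monomial in the $v_i$ whose support $I$ has size $k$. Hence
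\begin{equation}\label{eq:gr}
J_k/J_{k+1}=\nu_{k*}\cO_{\fN_k}(-D_k),
\end{equation}
where $D_k$ is the divisor $\prod_{i\in I}v_i=0$.

For a tuple $\vec\beta$ as in Theorem~\ref{thm:wall}, put $\bT_{\vec\beta}=\prod_{i=1}^k\bT_{\beta_i}$. Using the last $k$ markings, form
\[
\bG_{\vec\beta}=\bX^{\epsilon_+}_{g,n+k,\beta_0}\times_{Y^k}\bT_{\vec\beta},\qquad\bG_k=\Big[\coprod_{\vec\beta}\bG_{\vec\beta}\Big/\fS_k\Big].
\]

\begin{lemma}\label{lem:glue}
Gluing makes $\bG_k$ a gerbe with finite stabilizers over an open substack of $\bX^a\times_\fB\fN_k$. Over $Z^a$, this open substack coincides with the preimage of $\widetilde\bX$. Moreover, there are cartesian squares, compatible with $\fS_k$,
\[
\begin{CD}
\bG_{\vec\beta}@>(\ev,\,\mathrm{pr}_2)>>Y_{(n)}\times\bT_{\vec\beta}\\
@V\mathrm{pr}_1VV@VV\mathrm{id}\times\cev V\\
\bX^{\epsilon_+}_{g,n+k,\beta_0}@>\ev>>Y_{(n+k)},
\end{CD}
\]
in which the upper map $\ev$ is the evaluation of the glued quasimap.
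\end{lemma}
\begin{proof}
Order the $k$ chosen tails and choose a section of the gerbe at each of their nodes. The first choice is an $\fS_k$-torsor, and the second is a gerbe with finite stabilizers. The curve $C$ is the pushout of the tails $E_i$ and the rest $C'$ along these nodes \cite[Appendix A]{AGV}. On the two branches of a node, the bandings are inverse and the residues are opposite; this is the reason for $\iota$ in $\cev$. By the normalization sequence for $\cV$, the derived stack of quasimaps on $C$ is the fiber product over $(IX)^k$ of those on $C'$ and on the $E_i$. The vectors $v_i$ are the sections $v$ of $\LL\otimes q$, once $q$ is identified with the cotangent line of $C'$.

The function $v(x)$ vanishes on all of $C'$. So the condition defining $\widetilde\bX$ says that $C'$ is $\epsilon_+$-stable and that a chosen tail with $v_i=0$ has no marginal point. Over $Z^a$, Lemma~\ref{lem:constant} identifies the second condition with the one defining $\bT_{\beta_i}$.

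It remains to compare null-homotopies. We have $R\Gamma(E_i,\ol)=0$, and this vanishing gives the null-homotopy of $W$ on a tail. It also identifies $R\Gamma(C,\ol)$ with the fiber of the map $R\Gamma(C',\ol)\to\C^k$ given by the last $k$ residues, and it identifies $R\Gamma(C,\omega_C)$ with $R\Gamma(C',\omega_{C'})$. These identifications hold in families, and the second respects the traces. No choice of homotopy is involved, because on the classical stack of glued curves there are no maps of negative degree from $R\pi_*\omega[1]$ to $\cO$. So the square commutes. It is cartesian because the null-homotopies on the tails identify $Y_{(n+k)}\times_{Y^k}\bT_{\vec\beta}$ with $Y_{(n)}\times\bT_{\vec\beta}$.
\end{proof}

\subsection{Properness}

Let $\xi$ be a family of quasimaps over $O$ with $dW(u)=0$. Let $x$ be a nonspecial point of the special fiber, and $z$ a local coordinate at $x$. A \emph{bubbling} of $\xi$ at $x$ of \emph{thickness} $\delta\in\Q_{>0}$ is a family of quasimaps with three properties. Its coarse curve is the blowup at $x$ of an ideal $(z-z_0,\zeta)$, with $z_0,\zeta\in O$, $\val z_0>0$, and $\val\zeta=\delta$. It agrees with $\xi$ off the exceptional curve $E$. Finally, $L$ has degree $a$ on $E$.

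\begin{lemma}\label{lem:bubble}
If $\xi$ has a bubbling at $x$, then $\ell(x)=a$. Conversely, if $\ell(x)=a$, there are $\rho\in\Q_{>0}\cup\{\infty\}$ and $r\ge1$ with the following properties. A bubbling of thickness $\delta$ exists if and only if $\delta\le\rho$. It is unique, and its new node has order $r$. The curve $E$ contains a marginal point if and only if $\delta<\rho$.
\end{lemma}
\begin{proof}
Near $x$, write $u^*f=f(z)\be^{k_f}(dz)^{c_f}$ for $f\in S$, with $f(z)=\sum f_lz^l$ and $f_l\in O$. Keep the notation $m_f=k_fa-c_f$.

On the blowup, an extension of $L$ across $E$ is determined by its degree on $E$. In a bubbling, $L$ is therefore generated by $\zeta^a\be$ on the chart with coordinate $w=(z-z_0)/\zeta$, and by $(z-z_0)^a\be$ near the node. The bundle $\ol$ is generated by $dw$ and by $dz/(z-z_0)$, respectively. In these frames, $u^*f$ becomes
\begin{equation}\label{eq:frames}
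\zeta^{-m_f}f(z_0+\zeta w)\qquad\text{and}\qquad(z-z_0)^{-m_f}f(z).
\end{equation}
Restrict the second expressions to the branch other than $E$. They are regular at the node and not all zero there. This says that $\ell(x)=a$.

Now assume $\ell(x)=a$. Then $\val f_l>0$ for $l<m_f$, and $h_{m_h}$ is a unit for some $h\in S$. By Hensel's lemma for the $(m_h-1)$st derivative of $h$, we may translate $z$ so that $h_{m_h-1}=0$. Put
\[
\rho=\min\Big\{\frac{\val f_l}{m_f-l}:f\in S,\ l<m_f\Big\}.
\]
In a bubbling, the first expression in \eqref{eq:frames} has coefficients in $O$. For $f=h$, the coefficient of $w^{m_h-1}$ is a unit times $z_0/\zeta$. So $\val z_0\ge\delta$, and we may take $z_0=0$. Integrality of the remaining coefficients then says that $\delta\le\rho$. The blowup is determined by $\delta$, so Lemma~\ref{lem:extend} gives uniqueness.

Conversely, let $\delta\le\rho$ and blow up $(z,\zeta)$. Since $|Z|$ is proper, Lemma~\ref{lem:extend} extends the quasimap across $E$. By the frame criterion, $\zeta^a\be$ generates $L$ along $E$, so $L$ has degree $a$ on $E$. With $y=\zeta/z$, we have
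\[
z^{-m_h}h(z)=h_{m_h}+\sum_{l>m_h}h_lz^{l-m_h}+\sum_{l<m_h}\frac{h_l}{\zeta^{m_h-l}}\,y^{m_h-l}.
\]
This is a unit at the node, so the node is not a basepoint and we have a bubbling.

A marginal point on $E$ is a zero of order $m_h$ of the reduction of $\zeta^{-m_h}h(\zeta w)$. This polynomial has no term of degree $m_h-1$, so the point can only be $w=0$. By \eqref{eq:frames}, that point is marginal exactly when $\delta<\rho$.

Finally, let $\delta<\delta'\le\rho$. Let the node of the bubbling of thickness $\delta'$ have chart $[\{z'y'=t'\}/\bmu_r]$, with $(z')^r=z$. Choose $t$ with $t^r=\zeta$. The formula $(z',y')\mapsto(z',y't'/t)$ defines a representable morphism to this chart from $[\{z'y'=t\}/\bmu_r]$, which preserves $z$ and $dz/z$. Pulling back gives a representable extension without basepoints near the node of thickness $\delta$. The uniqueness argument in Lemma~\ref{lem:extend} is local, so that node also has order $r$.
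\end{proof}

\begin{proposition}\label{prop:proper}
The stack $\widetilde Z$ is Deligne--Mumford and proper over $\A^1$.
\end{proposition}
\begin{proof}
It is of finite type with affine stabilizers, so it suffices to check the valuative criterion.

Suppose first that $s=0$ in $O$. Each $Z^{\epsilon_+}_{g,n+k,\beta_0}\times_{Y^k}\bT_{\vec\beta}$ is proper, by Theorem~\ref{thm:proper} and Lemma~\ref{lem:tails}. By Lemma~\ref{lem:glue}, the fiber $\widetilde Z_0$ therefore receives a finite surjection from a proper stack. Separatedness and universal closedness descend along finite surjections, so $\widetilde Z_0$ is proper.

Now suppose that $s\ne0$. By \eqref{eq:general}, the generic fiber is $\epsilon_-$-stable. Let $\xi$ be its unique $\epsilon_-$-stable extension. If $s$ is a unit we are done, so assume that $\val s>0$.

Consider any extension in $\widetilde Z$. The nodes of its marginal tails are smoothed in the generic fiber. Contract these tails, and extend the quasimap over the resulting regular points. By Lemma~\ref{lem:bubble}, these points have length $a$. The degree of $A$ on the other components is unchanged. So the contracted family is $\epsilon_-$-stable, and it equals $\xi$. Thus every extension is obtained from $\xi$ by bubbling at marginal points, and every such bubbling lies in $Z^a$. Since $s$ vanishes on the special fiber, all marginal points of the special fiber of $\xi$ must be bubbled.

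At one such point, a bubbling of thickness $\delta\le\rho$ has $\val t=\delta/r$. The element $v=s/t$ lies in $O$ if and only if $\delta\le r\val s$, and it is a unit if and only if equality holds. The condition defining $\widetilde Z$ is that $v$ be a unit or that $\delta=\rho$. So there is exactly one solution,
\[
\delta=\min(\rho,\,r\val s).\qedhere
\]
\end{proof}

\section{Proof of Theorem~\ref{thm:wall}}\label{sec:proof}

Write $\cK$ for the virtual complex of $F$ on $\bX^a$. For a coherent sheaf $N$ on $\widetilde\fB$, let $\cK_N$ be the restriction to $\widetilde\bX$ of the external product of $\cK$ and $N$ over $\fB$. Since $\fB$ is smooth, $N$ has finite Tor-dimension over it. So $\cK_N$ is a periodic complex supported on $\widetilde Z$, and it depends exactly on $N$.

Put $\mathcal M=(\st,s)_*\cK_\cO$. By Proposition~\ref{prop:proper}, this is a $\C^*$-equivariant periodic complex on $\overline M\times\A^1$. Its weight spaces $\mathcal M_j$ are periodic complexes on $\overline M$, with maps $s\colon\mathcal M_{j-1}\to\mathcal M_j$. The sheaves $\mathcal H^0\mathcal M$ and $\mathcal H^1\mathcal M$ are finitely generated graded $\cO_{\overline M}[s]$-modules. Hence $\mathcal M_j=0$ for $j\ll0$, and $s$ is an isomorphism for $j\gg0$. By \eqref{eq:general}, the stable value is $\st_*\cK^{\epsilon_-}_{g,n,\beta}(F)$.

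Thus the $\mathcal M_j$ form a finite filtration of this complex, with associated graded $\st_*\cK_{J_0}$. The ideals $J_k$ are homogeneous, so they filter each weight space of $\st_*\cK_{J_0}$. Refining accordingly, we obtain a finite filtration with associated graded
\[
\bigoplus_{k\ge0}\st_*\cK_{J_k/J_{k+1}}.
\]

We now identify the $k$th summand. Pullback followed by pushforward along a gerbe with finite stabilizers is the identity. By \eqref{eq:gr}, base change, and Lemma~\ref{lem:glue}, the summand is therefore the pushforward from $\bG_k$ of $\cK|_{\bG_k}(-D_k)$. Here we use that only the part over $Z^a$ matters. The map $\bG_{\vec\beta}\to\bX^a$ has finite Tor-dimension. So by Section~\ref{sec:periodic}, the pullback of this complex to $\bG_{\vec\beta}$ is $\widehat Q$, where
\[
Q=(\ev,\mathrm{pr}_2)^*\big(F\boxtimes\cO(-D)\boxtimes\dots\boxtimes\cO(-D)\big).
\]
Base change in the square of Lemma~\ref{lem:glue}, together with \eqref{eq:mu}, gives
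\[
\mathrm{pr}_{1*}Q=\ev^*(F*\mu_{\beta_1}*\dots*\mu_{\beta_k}).
\]
This respects $\eta$, because the right side of the square is the zero fiber of the morphism $Y^n\times\bT_{\vec\beta}\to Y^{n+k}$ over $\A^1$. Hence
\begin{equation}\label{eq:term}
\mathrm{pr}_{1*}\widehat Q=\cK^{\epsilon_+}_{g,n+k,\beta_0}(F*\mu_{\beta_1}*\dots*\mu_{\beta_k}).
\end{equation}
The map $\st$ contracts the glued tails, so it factors through $\mathrm{pr}_1$. Pushing forward from the quotient by $\fS_k$ takes invariants. This proves the first statement of the theorem.

For the hybrid model, the contraction $c$ extends to a morphism $Z^a\to Z^{\epsilon_-}_{g,n,\beta}$, as follows. Locally on $\fB$, the marginal tail $E_i$, of class $\beta_i$, sweeps out a Cartier divisor $\mathcal E_i$ in the universal curve. Twist each $P(\alpha)$ by $\cO(\sum_ir_i\beta_i(\alpha)\mathcal E_i)$. The twisted bundles are trivial on the marginal tails, so they descend to the curve on which these tails are contracted. The coordinates $x_1,\dots,x_M$ vanish on $Z^a$, and we multiply the $p_j$ by the canonical section of $\cO(\sum_ir_ia\mathcal E_i)$. This creates basepoints of length $a$. On $\bG_k$ the result depends only on the quasimap on $C'$ and on $\vec\beta$, and it equals $b_{\vec\beta}\circ c\circ\mathrm{pr}_1$.

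The morphism $(c,s)\colon\widetilde Z\to Z^{\epsilon_-}_{g,n,\beta}\times\A^1$ is proper. By homotopy invariance of $G_0$, the class $(c,s)_*[\cK_\cO]$ has the same restriction to $s=1$ and to $s=0$. These restrictions are the pushforwards of
\begin{equation}\label{eq:special}
[\cK^{\epsilon_-}_{g,n,\beta}(F)]\qquad\text{and}\qquad\sum_k[\cK_{J_k/J_{k+1}}].
\end{equation}
The second statement now follows from \eqref{eq:term}.

All stacks, sheaves, and maps above are compatible with permutations of the markings. The argument can therefore be carried out on the quotients by a group of permutations, which gives the last statement.\qed

\section{Virtual cycles and broad vanishing}\label{sec:cycles}

We now restrict to the hybrid model. Let $\mathcal L$ be the line bundle associated with the character $(g,t)\mapsto g$, and let $IZ\subset IX$ be the zero section. Put
\[
F_\ct=\cO_{IZ}*\dots*\cO_{IZ},\qquad\bX^\ct=\bX^\epsilon_{g,n,\beta}\times_{(IX)^n}(IZ)^n.
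\]
The truncation $X^\ct$, with its obstruction theory, is the compact-type moduli space of \cite[Section 2.5]{CJR}. The only difference is our sections of the marking gerbes, which do not affect rational Chow groups.

For separated Deligne--Mumford quotient stacks there is a Riemann--Roch map $\tau\colon G_0\to A_*\otimes\Q$ \cite{EG}. It commutes with proper representable pushforward, and it takes the product with a vector bundle to the product with its Chern character. It commutes, up to Todd classes, with the Gysin maps of zero sections and Cartier divisors. It takes the structure sheaf of a pure-dimensional stack to its fundamental cycle plus lower terms.

The stack $X^\ct$ is a quotient stack. By \cite[Lemma 2.12]{EHKV}, it suffices to find a vector bundle on which the stabilizers act faithfully. Take the sum of the $\LL_i$, $\pi_*B$, and $\pi_*(B\otimes\mathcal L)$, where $B$ is a large divisible power of $L^\epsilon\otimes\ol$. An automorphism acting trivially on it fixes the coarse curve, the bundle $\mathcal L$ away from the special points, and the sections of the gerbes. By representability, it is trivial.

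\begin{proof}[Proof of Theorem~\ref{thm:2}(2)]
Since $W$ vanishes on $IZ$, evaluation gives a morphism $\sigma\colon\bX^\ct\to Y_{(0)}$, that is, a function of degree $-1$. It is the trace of $W(u)$, viewed as a point of the total space of $R\pi_*\omega$. So its differential is the cosection $\bar\sigma$ used in \cite{CJR}. By base change, $\cK^\epsilon_{g,n,\beta}(F_\ct)$ is the pushforward of $\widehat{\sigma^*\C}$.

A two-term resolution of the relative tangent complex presents $\bX^\ct$ as the derived zero locus of a section $\gamma$ of a vector bundle $E$ on a smooth stack $U$. Let $\mathcal I$ be the ideal of $X^\ct$ in $U$. Filter the Koszul algebra of $\gamma$ by
\[
\mathcal F^j=\bigoplus_i\mathcal I^{\max(j-i,0)}\Lambda^iE^\vee.
\]
The Rees algebra $\bigoplus_j\mathcal F^jt^{-j}$ is the Koszul algebra of $\gamma/t$ on the deformation of $U$ to the normal cone $\mathcal C\subset E|_{X^\ct}$.

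The quotient $\mathcal F^0/\mathcal F^1=\cO_{X^\ct}$ has no negative cohomology, so $\sigma$ lifts uniquely to $H^{-1}(\mathcal F^1)$. Thus $\sigma/t$ is a function of degree $-1$ on the derived zero locus of $\gamma/t$. Its value at $t=0$ is the image of $\sigma$ in
\[
H^{-1}(\mathcal F^1/\mathcal F^2)=H^0\big(X^\ct,\ker(E^\vee\to\mathcal I/\mathcal I^2)\big),
\]
which is $\bar\sigma$.

Consider the periodic complex obtained from $(\sigma/t)^*\C$. Locally, $\sigma$ is represented by a section $\alpha$ of $E^\vee$ extending $\bar\sigma$. The complex is then $\Lambda^\bullet E^\vee$, with differential the sum of contraction by $\gamma/t$ and multiplication by $\alpha$. It is therefore supported on $Z^\epsilon_{g,n,\beta}\times\A^1$. Comparing $t=1$ with $t=0$, we find that $[\cK^\epsilon_{g,n,\beta}(F_\ct)]$ is the class of the Koszul periodic complex on $\mathcal C$ defined by $\bar\sigma$ and the tautological section.

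By the comparison theorem of Oh and Sreedhar \cite[Section 3]{OS}, this class is $0^!_{E,\bar\sigma}[\cO_{\mathcal C}]$, where $0^!_{E,\bar\sigma}$ is the cosection-localized Gysin map of Kiem and Li \cite{KL}. In both $K$-theory and Chow theory, that map is built from zero-section Gysin maps, intersection with the negative of the exceptional divisor on the blowup of the degeneracy locus, and pushforward. The properties of $\tau$ listed above therefore give
\[
\tau[\cK^\epsilon_{g,n,\beta}(F_\ct)]=\operatorname{td}(E)^{-1}\cap0^!_{E,\bar\sigma}\,\tau[\cO_{\mathcal C}].
\]
The leading term is $0^!_{E,\bar\sigma}[\mathcal C]=[Z^\epsilon_{g,n,\beta}]^\vir$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:2}(3)]
We may take $i=1$ and fix the sector of the first marking. Let $x_1,\dots,x_e$ be the $x$-coordinates fixed in this sector. Its cohomology is $\C[H]/(H^N)$, where $H=c_1(\cO(1))$ and the $p_j$ are sections of $\cO(1)$. The Euler class in question is a nonzero multiple of $H^e$. So we may assume $e\ge1$, and we must show that
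\[
\ev_1^*H^m\cap[Z^\epsilon_{g,n,\beta}]^\vir=0\qquad\text{for }m=\max(N-e,0).
\]

Restrict the $W_j$ to $\C^e$. At a nonzero common zero, the differentials $dW_j$ on $\C^M$ are independent and invariant under the automorphism defining the sector. So they remain independent on $\C^e$. The common zero locus in $\C^e$ is therefore a cone of dimension $\max(e-N,0)$. After a general linear change of the $p_j$ and the dual change of the $W_j$, there is a weighted homogeneous regular sequence $G_1,\dots,G_e$ in $\C[x_1,\dots,x_e]$ with $G_j=W_j$ for $j\le\min(e,N)$.

Let $\Lambda$ be the complete intersection in the sector given by
\[
G_1=\dots=G_e=0,\qquad p_j=0\text{ for }j>e.
\]
At each point of $\Lambda$, some $p_j$ with $j\le\min(e,N)$ is a unit. There $W=\sum p_jW_j$ can replace $G_j$ in the list of equations. So $\Lambda$ is regularly embedded in $IX_0$, and $\cO_\Lambda$ is perfect on $Y_{(1)}$.

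The product of a perfect insertion with any insertion $F'$ is perfect. Indeed, this is a local question, and $\cO_{Y_{(1)}}*F'$ is the pullback of the pushforward of $F'$ to the smooth stack $Y^{n-1}$. Hence
\[
\cK^\epsilon_{g,n,\beta}(\cO_\Lambda*\cO_{IZ}*\dots*\cO_{IZ})=0.
\]

Filtering by degree in $x$ gives $[\cO_\Lambda]=Q\cdot(1-\cO(-1))^m[\cO_{IZ}]$ in this sector. Here $Q$ is the sum of line bundles associated with the finite-dimensional graded vector space $\C[x]/(G_1,\dots,G_e)$. Therefore
\[
\ev_1^*\big(Q\cdot(1-\cO(-1))^m\big)\cdot[\cK^\epsilon_{g,n,\beta}(F_\ct)]=0.
\]
Apply $\tau$ and take the part of dimension $m$ below the virtual dimension. By part (2), we obtain $\operatorname{rank}(Q)\,\ev_1^*H^m\cap[Z^\epsilon_{g,n,\beta}]^\vir=0$. Since $\operatorname{rank}(Q)>0$, the claim follows.
\end{proof}

\begin{remark}
The cycle identity of \cite{CJR} does not follow by simply applying $\tau$ to Theorem~\ref{thm:2}(1), because pushforward in $K$-theory also sees automorphisms of the tails. One should instead apply $\tau$ to \eqref{eq:special} before pushing forward. We only sketch this, as the outcome is known and is not used here. The leading terms are the virtual cycles of the $\bG_k$, and these split along the tails as in \cite[Section 4.3.4]{CJR}. Integrating over $\bT_\beta$ then gives the polynomial part of the hypergeometric series of Example~\ref{ex:I} at $z=-\psi$.
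\end{remark}

\begin{thebibliography}{99}
\bibitem{AGV} D. Abramovich, T. Graber, and A. Vistoli, \emph{Gromov--Witten theory of Deligne--Mumford stacks}, Amer. J. Math. 130 (2008).
\bibitem{AL} K. Aleshkin and C.-C. M. Liu, \emph{Wall-crossing for $K$-theoretic quasimap invariants I}, arXiv:2210.10315.
\bibitem{CTZ} Y. Cao, Y. Toda, and G. Zhao, \emph{$K$-theoretic pullbacks for Lagrangians on derived critical loci}, arXiv:2503.06025.
\bibitem{CGLLZ} H.-L. Chang, S. Guo, J. Li, W.-P. Li, and Y. Zhou, \emph{Stability conditions in the mathematical gauged linear sigma model}, arXiv:2312.11174.
\bibitem{CCK} D. Cheong, I. Ciocan-Fontanine, and B. Kim, \emph{Orbifold quasimap theory}, Math. Ann. 363 (2015).
\bibitem{CFGKS} I. Ciocan-Fontanine, D. Favero, J. Gu\'er\'e, B. Kim, and M. Shoemaker, \emph{Fundamental factorization of a GLSM, Part I: Construction}, arXiv:1802.05247.
\bibitem{CK} I. Ciocan-Fontanine and B. Kim, \emph{Quasimap wall-crossings and mirror symmetry}, arXiv:1611.05023.
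\bibitem{CJR} E. Clader, F. Janda, and Y. Ruan, \emph{Higher-genus wall-crossing in the gauged linear sigma model}, with an appendix by Y. Zhou, arXiv:1706.05038.
\bibitem{CR} E. Clader and D. Ross, \emph{Wall-crossing in genus-zero hybrid theory}, arXiv:1806.08442.
\bibitem{DG} V. Drinfeld and D. Gaitsgory, \emph{On some finiteness questions for algebraic stacks}, Geom. Funct. Anal. 23 (2013).
\bibitem{EG} D. Edidin and W. Graham, \emph{Riemann--Roch for equivariant Chow groups}, Duke Math. J. 102 (2000).
\bibitem{EHKV} D. Edidin, B. Hassett, A. Kresch, and A. Vistoli, \emph{Brauer groups and quotient stacks}, Amer. J. Math. 123 (2001).
\bibitem{FJR} H. Fan, T. Jarvis, and Y. Ruan, \emph{A mathematical theory of the gauged linear sigma model}, arXiv:1506.02109.
\bibitem{FK} D. Favero and B. Kim, \emph{General GLSM invariants and their cohomological field theories}, arXiv:2006.12182.
\bibitem{Gi} A. Givental, \emph{Permutation-equivariant quantum $K$-theory I}, arXiv:1508.02690.
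\bibitem{Ho} M. Hochster, \emph{The dimension of an intersection in an ambient hypersurface}, Lecture Notes in Math. 862, Springer, 1981.
\bibitem{KL} Y.-H. Kiem and J. Li, \emph{Localizing virtual structure sheaves by cosections}, Int. Math. Res. Not. (2020).
\bibitem{MT} J. Martens and M. Thaddeus, \emph{Variations on a theme of Grothendieck}, Compos. Math. 152 (2016).
\bibitem{OS} J. Oh and B. Sreedhar, \emph{Localization by $2$-periodic complexes and virtual structure sheaves}, arXiv:1909.12164.
\bibitem{Or} D. Orlov, \emph{Matrix factorizations for nonaffine LG-models}, Math. Ann. 353 (2012).
\bibitem{PV} A. Polishchuk and A. Vaintrob, \emph{Matrix factorizations and cohomological field theories}, J. Reine Angew. Math. 714 (2016).
\bibitem{Pr} A. Preygel, \emph{Thom--Sebastiani and duality for matrix factorizations}, arXiv:1101.5834.
\bibitem{St} S. Stephens, \emph{Strictly semistable quasimaps on the wall}, arXiv:2606.13783.
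\bibitem{TY} H.-H. Tseng and F. You, \emph{Wall-crossing in genus zero $K$-theoretic Landau--Ginzburg theory}, arXiv:1609.08176.
\bibitem{Wi} E. Witten, \emph{Phases of $N=2$ theories in two dimensions}, Nuclear Phys. B 403 (1993).
\bibitem{Wo} C. Woodward, \emph{Quantum Kirwan morphism and Gromov--Witten invariants of quotients I}, Transform. Groups 20 (2015).
\bibitem{ZZ} M. Zhang and Y. Zhou, \emph{$K$-theoretic quasimap wall-crossing}, arXiv:2012.01401.
\bibitem{Z1} Y. Zhou, \emph{Higher-genus wall-crossing in Landau--Ginzburg theory}, arXiv:1706.05109.
\bibitem{Z2} Y. Zhou, \emph{Quasimap wall-crossing for GIT quotients}, arXiv:1911.02745.
\end{thebibliography}

\end{document}
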